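# $X$-Secure $T$-Private Read and Write with Quasi-Polylogarithmic Communication

Claude

*Autonomous unpublished manuscript*

## Abstract

The ACSA-RW scheme of Jia and Jafar reads and updates one of $K$ secret-shared submodels while hiding its index from any $T$ servers. Its queries have length of order $K$, so it is efficient only for submodels of size $L\gg K$. We determine exactly when this cost can be avoided on the same storage. For every fixed choice of the system parameters, either a perfectly private read-write cycle needs only $L\cdot 2^{(\log\log K)^{O(1)}}$ symbols, or every scheme needs $\Omega(K)$.

The main ingredient splits an index into any fixed number of short keys, all but one of which may be pooled without revealing it. This gives $T$-private information retrieval from $T+1$ servers with quasi-polylogarithmic communication, where the best previous bound was $O(\sqrt K)$ for every $T\ge2$. It also gives $T$-private distributed point functions for $2T+1$ servers with quasi-polylogarithmic keys. Both server counts are the smallest possible. With $T$ more dimensions of redundancy, we obtain constant download and upload costs, which are optimal in the class of linear schemes that contains ACSA-RW. The construction builds on recent work of Ball, Podolskii and Prior for non-colluding servers.

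## I. Introduction

A private access to a distributed database has two costs: moving the data and addressing it. The capacity theory of private information retrieval (PIR) [2], [3] studies the first, and takes messages so long that the second is negligible. Jia and Jafar [1] carried this approach over to federated submodel learning, where users write as well as read. Their ACSA-RW scheme has constant download and upload costs and adapts to server dropouts. It sends each server a share of a $K$-dimensional unit vector, however, so each submodel must be much longer than the number of submodels. This excludes databases of many small records, such as embedding tables. Three questions arise when up to $T$ servers collude.

**Q1 Private Read:** How many servers are needed to read with communication below every power of $K$?

**Q2 Private Write:** How much storage redundancy is needed to write at such a cost?

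**Q3 The Price of Short Queries:** Which download and upload costs remain achievable when $L\ll K$?

For $T=1$ much is known about Q1. Subpolynomial communication was obtained from matching vectors [5], [6], [19]. Very recently Ball, Podolskii and Prior [7] reached $2^{O((\log\log K)^2)}$ with two servers. Collusion has remained expensive. The scheme of Woodruff and Yekhanin [4] uses $O(K^{1/\lfloor(2N-1)/T\rfloor})$ bits with $N$ servers, which is $O(\sqrt K)$ for $N=T+1\ge3$. The known route to subpolynomial communication, the transformation of Barkol, Ishai and Weinreb [8], uses at least $2^T$ servers.

Q2 is closely tied to distributed point functions (DPFs) [9], [10], that is, short keys that expand into additive shares of a vector with one nonzero entry. Here too the known subpolynomial constructions [7], [10], [11] tolerate one server, or need exponentially many servers in $T$. Stronger privacy is posed as a problem in [11]. For Q3, Fosli et al. [12] achieve PIR rate $1-dT/N$ with upload $O(K^{1/d})$. With subpolynomial upload they achieve rate $1-1/\Theta(\sqrt N)$ for $T=1$.

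*Overview:* We answer Q1 and Q2 for every fixed $T$ on the storage of [1]. Theorem 1 replaces the shared unit vector by short keys. Theorem 2 turns these keys into a read-write scheme with the dropout resilience of [1]. Theorem 3 shows that outside the range of Theorem 2 every scheme, linear or not, needs $\Omega(K)$ communication. It also settles Q3 for linear schemes with fixed encoders and decoders. Theorem 4 shows that this last restriction matters: two servers can achieve a constant rate with upload $K^{\epsilon}$.

*Notation:* We write $[N]=\{1,\dots,N\}$, and $\mathbf e_\theta$ is the $\theta$-th unit vector of length $K$. Logarithms and entropies are in bits unless stated otherwise. For a bit string $z$, we write $z^S=\prod_{i\in S}z_i$, and $z|_S$ for the restriction of $z$ to $S$. We assume $K\ge4$. Implied constants may depend on the field, on the number of servers or keys, and on $\epsilon$, but never on $K$ or $L$.

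## II. Problem Statement: Private Read and Write with Short Submodels

Fix integers $T,K_c\ge1$, $X,X_\Delta\ge0$ and $N\ge K_c+X$, and a field $\mathbb F_q$ of characteristic $p$ with $q\ge2N$. There are $K$ independent uniform submodels of $L=JK_c$ symbols each, where $N!$ divides $J$. For $j\in[J]$ and $i\in[K_c]$, the vector $\mathbf W_{j,i}\in\mathbb F_q^K$ collects symbol $(j,i)$ of every submodel.

Choose distinct field elements $\alpha_1,\dots,\alpha_N,\tilde f_0,\dots,\tilde f_{N-1}$, and define the poles $f_{j,i}=\tilde f_{(i+j)\bmod N}$. Server $n$ stores $\mathbf S_j(\alpha_n)$ for all $j\in[J]$, where

$$\mathbf S_j(\alpha)=\sum_{i\in[K_c]}\frac{\mathbf W_{j,i}}{\alpha-f_{j,i}}+\mathbf Z_j(\alpha)\tag{1}$$

and the $\mathbf Z_j$ are independent uniform vector polynomials of degree less than $X$. This is the storage of [1] with a simpler pole assignment. We use two elementary facts.

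- **(F1)** If $\deg\phi\le d$, then $\phi(\alpha)/(\alpha-f)$ equals $\phi(f)/(\alpha-f)$ plus a polynomial of degree less than $d$.
- **(F2)** Fix $R$ distinct poles $f_1,\dots,f_R$. The functions $\sum_l u_l/(\alpha-f_l)+\phi(\alpha)$ with $\deg\phi<d$ correspond bijectively to their values at any $R+d$ of the points $\alpha_n$. This follows by clearing denominators.

By (F2), the symbols held by any $K_c+X$ servers are independent and uniform, and they determine the whole storage.

Users arrive one at a time and keep no state. Each has a uniform index $\theta\in[K]$, a uniform increment $\Delta=(\Delta_{j,i})\in\mathbb F_q^L$, and private randomness. These are independent of each other, of the storage and of the past. A cycle has two phases.

*Read.* The servers in a known set $\mathcal S_r$ are unavailable. Each of the other $N_r$ servers receives a query and returns a function of the query and its storage. The user recovers submodel $\theta$ without error.

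*Write.* The servers in a known set $\mathcal S_w$ are unavailable and keep their storage. Each of the other $N_w$ servers receives a message, which may depend on everything the user has seen. It then replaces its storage by a function of that storage and of what it received. The result must have the form (1), with $\Delta$ added to submodel $\theta$.

The *view* of a set of servers is their initial storage together with all messages they ever receive. We require the following.

- **[$T$-Privacy]** The view of any $T$ servers is independent of the indices.
- **[$X_\Delta$-Security]** The view of any $X_\Delta$ servers is independent of the increments, even given the indices.
- **[$X$-Security]** The current storage of any $X$ servers is independent of the current submodels.

Messages have fixed lengths. The costs $D$ and $U$ are the numbers of symbols downloaded and uploaded in a cycle, divided by $L$. Define the margins

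$$R_r=N_r-(K_c+X+T-1),\qquad R_w=X-|\mathcal S_w|-(X_\Delta+T-1).$$

ACSA-RW meets all the requirements when $R_r,R_w\ge1$. Its costs are $D=N_r/R_r$ and $U=N_w/R_w+\Theta(K/L)$.

## III. Main Result: Short Keys Against $T$ Colluding Servers

**Theorem 1.** *Fix a prime $p$ and an integer $P\ge2$, and let $h=\lceil\log P\rceil$. There is a randomized map from $\theta\in[K]$ to keys $\kappa_1,\dots,\kappa_P$ and a vector $\boldsymbol\lambda\in\mathbb F_p^r$, and there are deterministic maps $\mathbf E_i$ from keys to $\mathbb F_p^{K\times r}$, such that:*

1. *$\sum_{i\in[P]}\mathbf E_i(\kappa_i)\,\boldsymbol\lambda=\mathbf e_\theta$ always;*
2. *the joint distribution of any $P-1$ keys does not depend on $\theta$;*
3. *the key lengths and $r$ are at most $2^{O((\log\log K)^{2h+1})}$.*

**Corollary 1.** *Fix $T$ and a finite field.*

*(a) There is a one-round, perfectly $T$-private PIR scheme for $K$ symbols replicated at $T+1$ servers, with total communication $2^{O((\log\log K)^{2\lceil\log(T+1)\rceil+1})}$.*

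*(b) There is a perfectly $T$-private DPF for $2T+1$ servers with keys of length $2^{(\log\log K)^{O(1)}}$. That is, for a scalar $\delta$, the keys expand into additive shares of $\delta\mathbf e_\theta$, and any $T$ of them reveal nothing about $(\theta,\delta)$.*

**Theorem 2.** *Let $T<N$ and $c=2\lceil\log\binom NT\rceil+1$. For some $\Gamma=2^{O((\log\log K)^c)}$, the following are achievable in every cycle.*

*(a) If $R_r\ge1$, the user reads with $\Gamma$ uploaded symbols and $D\le\Gamma$. If $R_w\ge1$ and $X-|\mathcal S_w|\ge2T$, the user writes with $U\le\Gamma$.*

*(b) If $R_r>T$ and $R_w>T$, respectively, the costs improve to*

$$D=\frac{N_r}{R_r-T},\qquad U\le\frac{N_w}{R_w-T}+\frac{\Gamma}{L}.$$

Part of the converse concerns the following two classes, which contain both ACSA-RW and the scheme of Theorem 2(b).

- A read is *linear with a fixed decoder* if each answer is a linear function of the storage, chosen by the query, and the user always applies the same linear map to the answers.
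- A write is *linear with a fixed encoder* if each server receives a query and a payload, and adds to its storage a linear function of the payload, chosen by the query. The queries are generated from $\theta$ and private randomness. The payloads are fixed linear functions of $\Delta$ and of separate uniform noise.

The fixed maps may depend on the dropout sets.

**Theorem 3.**

*(a) If $R_r\le0$, every scheme downloads at least $KL/N$ symbols.*

*(b) If $R_w\le0$ or $X-|\mathcal S_w|<2T$, every scheme uploads at least $(K-1)/16-\log(Kq)$ bits, however much it downloads.*

*(c) Suppose the queries have fewer than $(K-1)/4$ bits in total. A linear read with a fixed decoder then requires $R_r>T$ and $D\ge N_r/(R_r-T)$. A linear write with a fixed encoder requires $R_w>T$ and $U\ge N_w/(R_w-T)$.*

**Theorem 4.** *For every $\epsilon>0$ there is a perfectly private PIR scheme for two non-colluding replicated servers that uploads $O(K^\epsilon)$ bits and downloads $O(L+\log K)$ symbols.*

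### A. Observations

#### 1) The Read and Write Thresholds

Let $L$ be at most quasi-polylogarithmic in $K$. By Theorems 2 and 3, a cycle can be completed with quasi-polylogarithmic communication if

$$N_r\ge K_c+X+T\quad\text{and}\quad X-|\mathcal S_w|\ge T+\max(T,X_\Delta),$$

and it needs $\Omega(K)$ communication otherwise. There is no intermediate regime.

Short queries therefore suffice for reading whenever ACSA-RW can read. If $X_\Delta\ge T$, they also suffice for writing whenever ACSA-RW can write. With $K_c=1$, $X_\Delta\le T$ and no dropouts, the least number of servers that allows a sublinear cycle is $3T+1$.

#### 2) Optimality

Both server counts in Corollary 1 are minimal, by Theorem 3(a) and Lemma 5 below.

Within the linear classes above, Q3 has an exact answer: the costs are those of ACSA-RW with $T$ replaced by $2T$. Lengthening the queries from $\Gamma$ to $o(K)$ gains nothing. For replicated storage ($X=0$, $K_c=1$) the rate is $1-2T/N$, which needs upload of order $\sqrt K$ in [12].

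For unrestricted schemes we do not determine the optimal costs. Theorem 4 achieves a constant cost at $R_r=T=1$, where Theorem 3(c) excludes every fixed linear decoder.

#### 3) How a Short Key Can Stand for a Long Vector

Split the index as $z\oplus\gamma$, where server A knows $z$ and server B knows $\gamma$. The desired symbol is a sum of terms $F(z)G(\gamma)$. If $F$ lies in a small fixed space of "simple" functions, B can send its coefficients in a basis of that space, and the user evaluates at $z$.

Now let $F=F_1(z_1)F_2(z_2)F_3(z_3)$ and $G\in\{0,1\}$. Lemma 1 lets A compute $y_j=GF_j+(\text{simple})$ without learning $\gamma$. The majority polynomial

$$y_1y_2F_3+y_1F_2y_3+F_1y_2y_3-2y_1y_2y_3$$

equals $GF$ plus terms with at least two simple factors. Repeating such steps makes every term simple. Each answer is a low-degree polynomial in the server's key, so each server can in turn be replaced by two servers.

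#### 4) Comparison with [7]

For $T=1$, Corollary 1 is due to Ball, Podolskii and Prior. They obtain exponent $2$ over a prime field chosen according to $K$, and exponent $3$ over $\mathbb F_2$. The plan of Lemma 3 is theirs: reduce the degree in $z$ in stages, and treat the masks of one stage as hidden bits of the next. Their characteristic-two variant also uses blocks of logarithmic size.

Lemma 3 is the version of their result that we need. It works in every fixed characteristic, takes low-degree polynomials in long strings as input, and returns polynomials of the same kind. Our stage is based on interpolation and error correction, and we prove it in full.

Replacing a server by several is the player emulation idea [15]. It fails for matching-vector schemes, because their queries are too long to serve as indices again. The bound of [7] survives iteration. Used as a black box in the proof of Lemma 4, it gives PIR with exponent $2^h$. This is better than $2h+1$ for $T\le3$, but it grows linearly in $T$, whereas our exponent grows logarithmically.

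#### 5) On the Scope of the Results

The results are asymptotic in $K$ for fixed $N$. The constants are large, and we do not bound the servers' computation. Theorem 3 concerns the storage (1). It does not apply to distributed oblivious RAM constructions that relocate data and use extra storage, such as the hierarchical ones in [13].

## IV. Proof of Theorem 1

An element of $\mathbb F_p$ is stored as its $w=\lceil\log p\rceil$ binary digits, and it is a linear function of them. Lemmas 1 and 2 hold over any field $\mathbb F$ of characteristic $p$. In the rest of this section $\mathbb F=\mathbb F_p$.

**Definition 1 (Punctured Sharing).** Let $\gamma$ be a bit string, $\mathcal U$ a finite set and $z\in\mathcal U$. Draw vectors $\beta=(\beta_u)_{u\in\mathcal U}$ over $\mathbb F_p$, uniformly subject to $\sum_u\beta_u=\gamma$. The sharing *punctured at $z$* is $\beta$ with $\beta_z$ replaced by zero.

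The distribution of $\beta$ does not depend on $z$. The shares other than $\beta_z$ are independent and uniform, whatever $\gamma$ is.

**Definition 2 (Interpolating Space).** A linear space $\mathcal C$ of functions $\mathcal U\to\mathbb F$ is *$m$-interpolating* if any prescribed values on at most $m$ points are attained by a member of $\mathcal C$.

**Proposition 1.** *The polynomials of degree at most $d$ on $\{0,1\}^b$ are $2^d$-interpolating.*

*Proof.* We show by induction that degree at most $\log|I|$ suffices on a nonempty set $I$. A constant suffices for one point. Otherwise choose a function $\ell\in\{u_i,1-u_i\}$ that splits $I$ into nonempty parts $I_0$ and $I_1$, with $\ell=0$ on $I_0$, $\ell=1$ on $I_1$, and $|I_1|\le|I|/2$. Interpolate the target $F$ on $I_0$ by $F_0$, and interpolate $F-F_0$ on $I_1$ by $F_1$. Then $F_0+\ell F_1$ works. ∎

**Proposition 2.** *For every $t\ge1$ there is a linear code over $\mathbb F_p$ of length $16t$, dimension $t$ and distance greater than $2t$.*

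*Proof.* Take a uniform generator matrix. A fixed nonzero message gives weight at most $2t$ with probability at most $\binom{16t}{2t}p^{-14t}\le2^{9t}p^{-14t}$. The union bound over all messages is at most $2^{9t}p^{-13t}<1$. ∎

**Definition 3 (Block Estimate).** Let $\mathcal C$ be $m$-interpolating and let $F:\mathcal U\to\mathbb F$. For each $I\subseteq\mathcal U$ with $|I|\le m$, fix $F_I\in\mathcal C$ that agrees with $F$ on $I$, taking $F_\emptyset=0$. For a polynomial $G$ of degree at most $m$, expand

$$G\Big(\sum_u\beta_u\Big)=\sum_{|I|\le m}G_I(\beta),$$

where $G_I$ collects the monomials that involve exactly the shares indexed by $I$. Define

$$\Phi[G,F](\beta,z)=\sum_{|I|\le m}G_I(\beta)\,\big(F(z)-F_I(z)\big).$$

Grouping monomials by the shares they involve is a classical device [14].

**Lemma 1.**

*(i) The value of $\Phi[G,F](\beta,z)$ is unchanged when $\beta$ is punctured at $z$.*

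*(ii) For fixed $\beta$, the function $z\mapsto\Phi[G,F](\beta,z)-G(\gamma)F(z)$ lies in $\mathcal C$.*

*(iii) $\Phi[G,F]$ is linear in $G$, and $\Phi[1,F]=F$.*

*Proof.* If $z\in I$, then $F(z)-F_I(z)=0$. If $z\notin I$, then $G_I$ does not involve $\beta_z$. This proves (i). The function in (ii) is $-\sum_IG_I(\beta)F_I$. Part (iii) follows from the definition. ∎

**Lemma 2.** *Consider $\nu$ blocks. Block $j$ has a variable $z_j\in\mathcal U_j$, a function $F_j$ on $\mathcal U_j$, a $pd$-interpolating space $\mathcal C_j$, and its own sharing of the same string $\gamma$. Let $G,\chi_1,\dots,\chi_\nu$ be polynomials in $\gamma$ over $\mathbb F_p$, with $\deg\chi_j\le d$. Suppose that a map $g:\mathbb F_p^\nu\to\mathbb F_p$ satisfies $g(y)=G(\gamma)$ whenever $y$ differs from $(\chi_j(\gamma))_j$ in fewer than $t$ places. Put*

$$a=\sum_{y\in\mathbb F_p^\nu}g(y)\prod_{j\in[\nu]}\Phi_{j,y_j},\qquad \Phi_{j,v}=\Phi\big[1-(\chi_j-v)^{p-1},F_j\big].$$

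*Then $a$ has degree at most $\nu pd$ in the shares, and its value is unchanged when each sharing $j$ is punctured at $z_j$. For fixed shares, $G(\gamma)\prod_jF_j-a$ is a linear combination of products $\prod_jF'_j(z_j)$, each having $F'_j\in\mathcal C_j$ for at least $t$ indices $j$.*

*Proof.* The first two claims follow from Definition 3 and Lemma 1(i).

The polynomial $\sum_{v\in\mathbb F_p}\big(1-(\chi-v)^{p-1}\big)$ has degree less than $p$ in $\chi$ and equals $1$ on $\mathbb F_p$, so it is identically $1$. By Lemma 1(iii), $\sum_v\Phi_{j,v}=F_j$. Hence

$$G(\gamma)\prod_jF_j-a=\sum_y\big(G(\gamma)-g(y)\big)\prod_j\Phi_{j,y_j}.$$

A term with a nonzero coefficient has $y_j\ne\chi_j(\gamma)$ for at least $t$ indices $j$. For each of them $1-(\chi_j(\gamma)-y_j)^{p-1}=0$, so $\Phi_{j,y_j}\in\mathcal C_j$ by Lemma 1(ii). ∎

**Lemma 3.** *Let $M,m\ge2$. There is a randomized map from $x\in\{0,1\}^M$ to two bit strings $\kappa_A,\kappa_B$ of length $M^{O(\log^2m)}$ and a vector $\boldsymbol\mu$ over $\mathbb F_p$ of length $M^{O(\log m)}$, with the following properties. The distribution of each string alone does not depend on $x$. For every polynomial $f$ of degree at most $m$, there are polynomials $a$ and $c_l$ of degree $m^{O(1)}$ such that, always,*

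$$f(x)=a(\kappa_A)+\sum_l\mu_l\,c_l(\kappa_B).\tag{2}$$

*Proof.* Set $\sigma=\lceil64\ln m\rceil$, $m_s=(32p)^sm$ and $b=2\lceil\log m_\sigma\rceil$. Then $m_\sigma=m^{O(1)}$ and $b=O(\log m)$.

*Keys.* Draw $\gamma^{(0)}\in\{0,1\}^M$ uniformly and let $z=x\oplus\gamma^{(0)}$. For $s=0,\dots,\sigma-1$ in turn, proceed as follows. For every $b$-subset $B\subseteq[M]$, draw a fresh sharing of $\gamma^{(s)}$ indexed by $\{0,1\}^B$. Let $\gamma^{(s+1)}$ be $\gamma^{(s)}$ followed by the digits of all these shares.

The key $\kappa_B$ is $\gamma^{(\sigma)}$. The key $\kappa_A$ consists of $z$ and all the sharings, where a sharing for $B$ is punctured at $z|_B$. The vector $\boldsymbol\mu$ lists the monomials $z^S$ with $|S|<16b$.

Each stage multiplies the length by at most $1+w(2M)^b=M^{O(\log m)}$, which gives the stated sizes.

*Privacy.* The key $\kappa_B$ is generated without reference to $x$. In $\kappa_A$, the string $z$ is uniform. Given $z$ and everything drawn earlier, the unpunctured shares of each stage are independent and uniform. So neither distribution depends on $x$.

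*Invariant.* We show that for each $s\le\sigma$,

$$f(x)=a_s(\kappa_A)+\rho_s(z,\gamma^{(s)}),$$

where $\deg a_s\le m_s+m$ and $\rho_s$ is a linear combination of terms $z^SG(\gamma^{(s)})$. In each term $G$ is a monomial of degree at most $m_s$, and either $|S|<16b$ or $|S|\le(63/64)^sm$.

For $s=0$, take $f$ multilinear, set $a_0=0$, and substitute $x_i=z_i+\gamma^{(0)}_i-2z_i\gamma^{(0)}_i$.

*Inductive step.* Keep the terms with $|S|<16b$. For any other term put

$$t=\left\lfloor\frac{|S|}{16b}\right\rfloor\ge\frac{|S|}{32b}.$$

Choose disjoint $b$-subsets $B_1,\dots,B_{16t}$ of $S$, and let $S_0$ be the rest of $S$. Block $j$ has the variable $z|_{B_j}$, the function $F_j=z^{B_j}$, and the stage-$s$ sharing for $B_j$. Its space $\mathcal C_j$ consists of the polynomials of degree at most $b/2$, which is $m_\sigma$-interpolating by Proposition 1.

Factor $G=G_1\cdots G_t$ into monomials of degree at most $d=\lceil m_s/t\rceil$. Since $t\le m_s$, we have $d\le2m_s/t$. Also $pd\le pm_s\le m_\sigma$. Encode $(G_1,\dots,G_t)$ by the code of Proposition 2. The code is linear, so its symbols $\chi_1,\dots,\chi_{16t}$ have degree at most $d$. Let $g$ decode to a nearest codeword and multiply the $t$ message symbols.

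Lemma 2 now gives a function $a$ of degree at most $16tpd\le m_{s+1}$ in the shares. Since puncturing does not change it, $z^{S_0}a$ is a polynomial in $\kappa_A$ of degree at most $m_{s+1}+m$. We add it to $a_s$. In terms of the full shares, what remains is

$$z^SG-z^{S_0}a=\sum_{S'\subseteq S}z^{S'}H_{S'}(\gamma^{(s+1)}),\qquad\deg H_{S'}\le m_{s+1}.$$

Fix any value that $\gamma^{(s+1)}$ can take. By Lemma 2, the left side is a function of $z$ of degree at most $|S|-tb/2\le(63/64)|S|$. Multilinear expansions are unique, so $H_{S'}$ vanishes at this value for all larger sets $S'$. We delete those terms and split the other $H_{S'}$ into monomials. Doing this for every term proves the invariant for $s+1$.

Finally $(63/64)^\sigma m\le1$, so every term of $\rho_\sigma$ has $|S|<16b$. Grouping the terms by $S$ gives (2). ∎

**Lemma 4.** *Fix $h\ge0$ and let $M,m\ge2$. There is a randomized map from $x\in\{0,1\}^M$ to $2^h$ keys and a vector $\boldsymbol\lambda$, all of length $M^{O(\log^{2h}m)}$, with the following properties. The distribution of any $2^h-1$ keys does not depend on $x$. For every $f$ of degree at most $m$ there are row-vector functions $E_i^f$ with $f(x)=\sum_iE_i^f(\kappa_i)\boldsymbol\lambda$.*

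*Proof.* For $h=0$, take $\kappa_1=x$, $\boldsymbol\lambda=1$ and $E_1^f=f$.

For $h\ge1$, apply Lemma 3 to $x$. Then apply the case $h-1$ to $\kappa_A$ and to $\kappa_B$, with independent randomness and with parameters $M'=M^{O(\log^2m)}$ and $m'=m^{O(1)}$. This gives two groups of keys, $A$ and $B$, and vectors $\boldsymbol\lambda_A,\boldsymbol\lambda_B$. By (2),

$$f(x)=\sum_{i\in A}E_i^{a}(\kappa_i)\,\boldsymbol\lambda_A+\sum_{i\in B}\sum_lE_i^{c_l}(\kappa_i)\,(\mu_l\boldsymbol\lambda_B).$$

This has the required form with $\boldsymbol\lambda=(\boldsymbol\lambda_A,\boldsymbol\mu\otimes\boldsymbol\lambda_B)$, which does not depend on $f$. All lengths are at most

$$M^{O(\log m)}\,(M')^{O(\log^{2h-2}m')}=M^{O(\log^{2h}m)}.$$

Suppose the missing key belongs to group $A$. Given $(x,\kappa_A,\kappa_B)$, the other keys of group $A$ have a fixed distribution and are independent of group $B$. Group $B$ is generated from $\kappa_B$ alone, whose distribution does not depend on $x$. The other case is symmetric. ∎

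To prove Theorem 1, let $x$ be the binary expansion of $\theta-1$ and take $M=m=\lceil\log K\rceil$. The indicator $f_k$ of the event $\theta=k$ is a polynomial of degree at most $m$ in $x$. Let row $k$ of $\mathbf E_i$ be $E_i^{f_k}$. If $P<2^h$, merge the surplus keys into $\kappa_P$ and add their matrices. ∎

*Proof of Corollary 1.* For (a), take $P=T+1$. Server $i$ holds the database $\mathbf W$ and returns $\mathbf W^{\mathsf T}\mathbf E_i(\kappa_i)$. The user adds the answers and multiplies by $\boldsymbol\lambda$.

For (b), index the keys by the $T$-subsets $\mathcal A$ of $[2T+1]$, and split $\delta\boldsymbol\lambda$ into uniform additive shares $\mathbf v_{\mathcal A}$. Give $(\kappa_{\mathcal A},\mathbf v_{\mathcal A})$ to every server outside $\mathcal A$. Then $\delta\mathbf e_\theta=\sum_{\mathcal A,\mathcal B}\mathbf E_{\mathcal A}(\kappa_{\mathcal A})\mathbf v_{\mathcal B}$, and each term is assigned to one server outside $\mathcal A\cup\mathcal B$. A coalition $\mathcal A$ lacks one key and one share, so it learns nothing. ∎

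## V. Proof of Theorem 2

We combine Theorem 1 with the conversion from replicated to polynomial shares [16], and with the packing and null-shaping of [1].

**Definition 4 (Compressed Query).** Apply Theorem 1 with one key $\kappa_{\mathcal A}$ for each $T$-subset $\mathcal A\subseteq[N]$. When server $n$ is first contacted in a cycle, it receives the keys with $n\notin\mathcal A$. For a pole $f$, let

$$\mathbf Q_f(\alpha)=\sum_{\mathcal A}\mathbf E_{\mathcal A}(\kappa_{\mathcal A})\prod_{n\in\mathcal A}\frac{\alpha-\alpha_n}{f-\alpha_n}.$$

Then $\deg\mathbf Q_f\le T$ and $\mathbf Q_f(f)\boldsymbol\lambda=\mathbf e_\theta$. Server $n$ can compute $\mathbf Q_f(\alpha_n)$, because the terms it lacks vanish at $\alpha_n$.

For each of the $N$ poles, the user also draws a uniform vector polynomial $\boldsymbol\Lambda_f$ of degree at most $T$ with $\boldsymbol\Lambda_f(f)=\boldsymbol\lambda$. Server $n$ receives $\boldsymbol\Lambda_f(\alpha_n)$ with its keys. All of this amounts to $2^{O((\log\log K)^c)}$ symbols.

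**Read.** For each $(j,i)$ write $f=f_{j,i}$ and $\pi_{j,i}(\alpha)=\prod_{i'\ne i}\frac{\alpha-f_{j,i'}}{f-f_{j,i'}}$. Then $(\alpha-f)\pi_{j,i}\mathbf S_j$ is a polynomial of degree at most $K_c+X-1$ whose value at $f$ is $\mathbf W_{j,i}$. By (F1),

$$\mathbf A_{j,i}:=\pi_{j,i}\,\mathbf S_j^{\mathsf T}\mathbf Q_f=\frac{\mathbf W_{j,i}^{\mathsf T}\mathbf Q_f(f)}{\alpha-f}+\big(\text{degree}<K_c+X+T-1\big).$$

For part (a), server $n$ returns every $\mathbf A_{j,i}(\alpha_n)$. Since $N_r\ge K_c+X+T$, the user finds the numerator by (F2). Multiplying it by $\boldsymbol\lambda$ gives the desired symbol, so $D=N_rr$.

For part (b), observe that

$$\mathbf A_{j,i}\boldsymbol\Lambda_f=\frac{\mathbf W_{j,i}^{\mathsf T}\mathbf e_\theta}{\alpha-f}+\big(\text{degree}<K_c+X+2T-1\big).$$

Divide $[J]$ into runs of $R_r-T$ consecutive indices. For each run and each $i$, server $n$ returns the sum of these scalars over the run, evaluated at $\alpha_n$. The poles in this sum are distinct, and $(R_r-T)+(K_c+X+2T-1)=N_r$. By (F2), the $N_r$ answers give $R_r-T$ desired symbols.

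**Write.** Suppose that for each $(j,i)$ the available servers hold the values of a vector polynomial $\mathbf V_{j,i}$ such that

$$\deg\mathbf V_{j,i}\le X-T-|\mathcal S_w|,\qquad\mathbf V_{j,i}(f_{j,i})=\Delta_{j,i}\boldsymbol\lambda.\tag{3}$$

Put $\Omega_f(\alpha)=\prod_{n\in\mathcal S_w}\frac{\alpha-\alpha_n}{f-\alpha_n}$, and update

$$\mathbf S_j\leftarrow\mathbf S_j+\sum_{i\in[K_c]}\frac{\Omega_{f_{j,i}}\mathbf Q_{f_{j,i}}\mathbf V_{j,i}}{\alpha-f_{j,i}}.$$

Each numerator has degree at most $X$ and takes the value $\Delta_{j,i}\mathbf e_\theta$ at its pole. By (F1), the new storage has the form (1) with the correct submodels. The added term vanishes at every server in $\mathcal S_w$.

For part (a), draw $\mathbf V_{j,i}$ uniformly among polynomials of degree at most $\max(T,X_\Delta)$ with the prescribed value, and send its evaluations. The hypotheses give (3), and the payload is $N_wrL$ symbols.

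For part (b), divide $[J]$ into runs of $R_w-T$ consecutive indices. For each run and each $i$, draw a uniform scalar polynomial $\psi$ of degree less than $R_w-T+X_\Delta$, subject to $\psi(f_{j,i})=\Delta_{j,i}$ throughout the run. Send $\psi(\alpha_n)$ to server $n$, and let $\mathbf V_{j,i}=\psi\,\boldsymbol\Lambda_{f_{j,i}}$. Its degree is at most $R_w+X_\Delta-1=X-T-|\mathcal S_w|$, so (3) holds. The payload is $N_wL/(R_w-T)$ symbols.

**Privacy and security.** A coalition $\mathcal A$ of $T$ servers lacks $\kappa_{\mathcal A}$, so its keys are independent of $\theta$. Given $\theta$, $\Delta$, $\boldsymbol\lambda$ and all keys, its values of the $\boldsymbol\Lambda_f$ are independent and uniform. The same holds for its values of the $\mathbf V_{j,i}$ in part (a). The polynomials $\psi$ depend only on $\Delta$ and fresh noise. This proves $T$-privacy.

The keys and the $\boldsymbol\Lambda_f$ do not depend on $\Delta$. Under the same conditioning, any $X_\Delta$ values of each transmitted $\mathbf V_{j,i}$ or $\psi$ are uniform. This proves $X_\Delta$-security.

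No upload depends on the storage, and users have independent randomness, so both properties extend to the entire history. For the same reason, the current noise is the initial noise plus a quantity independent of it. It therefore stays uniform and independent of the submodels, which gives $X$-security. ∎

### A. Example

Take $N=8$, $X=4$ and $T=X_\Delta=K_c=1$ as in [1], with no dropouts. Then $R_r=R_w=3$. ACSA-RW has costs $(8/3,8/3)$ when $L\gg K$, and Theorem 2(b) gives $(4,4)$ as soon as $L\gg\Gamma$.

Now raise $T$ and $X_\Delta$ to $2$. Then $R_r=2$, $R_w=1$ and $X=2T$, so Theorem 2(a) still applies. If one server drops out of the write phase, Theorem 3(b) excludes every scheme with sublinear upload.

## VI. Proof of Theorem 3

The following lemma is an entropy form of the known impossibility of short information-theoretic two-party DPFs [9], [10].

**Lemma 5.** *Let $\theta$ be uniform on $[K]$. Let $\mathbf d_1,\mathbf d_2\in\mathbb F_q^K$ each be independent of $\theta$. Suppose $\mathbf d_1+\mathbf d_2=\delta\mathbf e_\theta$, where $\Pr[\delta=0\mid\theta=k]\le1/2$ for all $k$. Then $H(\mathbf d_1)+H(\mathbf d_2)\ge(K-1)/4$.*

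*Proof.* Fix $k<K$. Let $\phi_i$ be the best predictor of $\mathbf d_i(k)$ from the prefix $\mathbf d_i({<}k)$, and let $\varepsilon_i$ be its error probability. Since $1-u\le-\log u$, we have $\varepsilon_i\le H(\mathbf d_i(k)\mid\mathbf d_i({<}k))$. By independence, $\varepsilon_i$ is also the error probability given any value of $\theta$.

Consider the event

$$\phi_1(\mathbf d_1({<}k))+\phi_2(-\mathbf d_1({<}k))=0.$$

It depends only on $\mathbf d_1$, so its probability is the same for every $\theta$. When $\theta\ge k$, we have $\mathbf d_2({<}k)=-\mathbf d_1({<}k)$. Given $\theta=K$, the event therefore has probability at least $1-\varepsilon_1-\varepsilon_2$. Given $\theta=k$, it has probability at most $1/2+\varepsilon_1+\varepsilon_2$. Hence $\varepsilon_1+\varepsilon_2\ge1/4$. Sum over $k<K$ and apply the chain rule. ∎

We also need a parity check. For a set $\mathcal Y$ of $X+1$ servers, take a nonzero vector $(\zeta_n)_{n\in\mathcal Y}$ that annihilates the evaluations of all polynomials of degree less than $X$. By (F2), each $\omega_{j,i}=\sum_n\zeta_n/(\alpha_n-f_{j,i})$ is nonzero. If $\mathbf S'_j$ is the storage after a write, then

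$$\sum_{n\in\mathcal Y}\zeta_n\big(\mathbf S'_j(\alpha_n)-\mathbf S_j(\alpha_n)\big)=\delta\mathbf e_\theta,\qquad\delta=\sum_i\omega_{j,i}\Delta_{j,i}.\tag{4}$$

**Part (a).** That the rate vanishes in this range is known for $X=0$ [17] and for $K_c=1$ [18]. We include a proof for (1), with entropies in $q$-ary units.

If $N_r<K_c+X$, the available storage does not determine the submodel. Otherwise let $\mathcal I$ consist of $K_c+X$ available servers. For $n\in\mathcal I$, let $\mathcal T_n$ consist of $n$ and the available servers outside $\mathcal I$, so that $|\mathcal T_n|\le T$.

Write $S_{n,k}$ for the part of server $n$'s storage that belongs to submodel $k$. These parts are independent over $n\in\mathcal I$ and $k\in[K]$. With $Q$, $A$ and $\mathcal Z$ denoting the queries, the answers and the user's randomness,

$$L\le I(S_{\mathcal I,k};A\mid\mathcal Z,\theta=k)\le\sum_{n\in\mathcal I}I\big(S_{n,k};A_{\mathcal T_n}\mid S_{\mathcal I\setminus n},Q_{\mathcal T_n},\theta=k\big).$$

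The second step uses the chain rule and the independence of $S_{n,k}$ from $S_{\mathcal I\setminus n}$. Given $S_{\mathcal I\setminus n}$ and $\mathcal Z$, only the answers of $\mathcal T_n$ are unknown, and they depend on $\mathcal Z$ only through $Q_{\mathcal T_n}$.

The queries are independent of the storage, so privacy lets us drop the condition $\theta=k$ on the right. Summing over $k$, and using the independence of the $S_{n,k}$, gives $KL\le\sum_{n\in\mathcal I}H(A_{\mathcal T_n})\le N\cdot DL$.

**Part (b).** Choose $\mathcal Y$ to contain as many write dropouts as possible. Split its other members into sets $\mathcal A_1$ and $\mathcal A_2$ with $|\mathcal A_2|\le T$. We can arrange $|\mathcal A_1|\le T$ if $X-|\mathcal S_w|<2T$, and $|\mathcal A_1|\le X_\Delta$ if $R_w\le0$.

Let $\mathbf d_i$ be the contribution of $\mathcal A_i$ to (4) for $j=1$. It is a function of the view of $\mathcal A_i$. Moreover, $\delta$ is uniform and independent of $\theta$.

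Suppose $C$ bits are uploaded, and let $Y$ consist of these bits, $\theta$ and $\delta$. Given $Y$, each $\mathbf d_i$ is determined by the old storage $S_{\mathcal A_1}$, and also by the old storage $S_{\mathcal A_2}$. These two storages are independent, since $X+1\le K_c+X$. Thus $H(\mathbf d_i\mid Y)\le I(S_{\mathcal A_1};S_{\mathcal A_2}\mid Y)\le H(Y)$, and

$$H(\mathbf d_i)\le2H(Y)\le2\big(C+\log(Kq)\big).\tag{5}$$

In the first case both $\mathbf d_i$ are independent of $\theta$, and Lemma 5 with (5) gives the bound.

In the second case, security for $\mathcal A_1$ and privacy for $\mathcal A_2$ give, for every $k$,

$$\log q=H(\delta\mid\mathbf d_1,\theta=k)\le H(\mathbf d_2(k)\mid\mathbf d_2({<}k),\theta=k)=H(\mathbf d_2(k)\mid\mathbf d_2({<}k)).$$

Hence $H(\mathbf d_2)\ge K$, and (5) again gives the bound.

**Part (c), read.** Let $\mathcal B$ be any set of $\max(R_r-T,0)$ available servers, and suppose they return fewer than $L$ symbols. The decoder is fixed and linear, so some fixed nonzero functional $\xi$ of the desired submodel is decoded without them. The set $\mathcal R$ of the other available servers has at most $K_c+X+2T-1$ members.

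Choose $K_c+X$ servers, as many as possible from $\mathcal R$. Their contents are free coordinates for the encoding of one submodel. So some encoding on which $\xi$ takes a value $\delta\ne0$ is nonzero at only one of them. It is then nonzero at no more than $2T$ servers of $\mathcal R$.

Store this encoding in position $k$ and zero elsewhere, and let $d_n(k)$ be the contribution of server $n$ to the decoded value of $\xi$. Each vector $d_n$ depends only on the query of server $n$, and $\sum_nd_n=\delta\mathbf e_\theta$. Grouping the contributing servers into two sets of size at most $T$ contradicts Lemma 5 and the bound on the query length.

Thus every such $\mathcal B$ returns at least $L$ symbols. In particular $R_r>T$, and averaging over $\mathcal B$ gives the bound on $D$.

**Part (c), write.** Let $\mathcal B$ be any set of $\max(R_w-T+X_\Delta,0)$ available servers, so that $|\mathcal B\cup\mathcal S_w|\ge X+1-2T$. We claim that the payloads of $\mathcal B$ determine $\Delta$.

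If not, linearity gives a nonzero $\Delta$ and a noise value for which these payloads vanish. Fix both. The servers in $\mathcal B\cup\mathcal S_w$ do not change, and the change at any other server depends only on its query. Choose a set $\mathcal X$ of $X$ servers, as many as possible from $\mathcal B\cup\mathcal S_w$, and a row $j$ in which $\Delta$ is nonzero.

By (F2), the function $\sum_i\Delta_{j,i}/(\alpha-f_{j,i})$ differs at some server $n_0$ from its interpolant of degree less than $X$ on $\mathcal X$. So (4) with $\mathcal Y=\mathcal X\cup\{n_0\}$ has $\delta\ne0$ and at most $2T$ contributing servers. This contradicts Lemma 5 as before, and proves the claim.

Any $X_\Delta$ payloads are independent of $\Delta$. Hence $R_w>T$, and any $R_w-T$ available servers receive at least $L$ payload symbols. Averaging gives the bound on $U$. ∎

## VII. Proof of Theorem 4

We repeat the proof of Lemma 3 with a constant number of large blocks. Choose $\nu$ so that $\sigma=\lfloor\log\nu\rfloor+1$ satisfies $(\sigma+1)/\nu\le\epsilon$. Let $n_0=\lceil K^{1/\nu}\rceil$ and $m_s=(p\nu)^s\nu$.

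View $\theta$ as an element of $\mathbb Z_{n_0}^\nu$, and write $\theta=z+u$ with $u$ uniform. Let $\gamma^{(0)}$ consist of the one-hot encodings of $u_1,\dots,u_\nu$. In each of $\sigma$ stages and for each $j\in[\nu]$, draw a sharing of the current string indexed by $\mathbb Z_{n_0}$, to be punctured at $z_j$. Form $\gamma^{(s+1)}$, $\kappa_A$ and $\kappa_B$ as in Lemma 3. Privacy follows in the same way, and the keys have length $O(n_0^{\sigma+1})=O(K^\epsilon)$.

Let $\mathbb F$ be the smallest extension of $\mathbb F_q$ with at least $n_0$ elements, and label $\mathbb Z_{n_0}$ by distinct elements of $\mathbb F$. The univariate polynomials of degree less than $m_\sigma$ form an $m_\sigma$-interpolating space $\mathcal C$. Extend a basis of $\mathcal C$ to a basis of all functions on $\mathbb Z_{n_0}$, and call the added functions *live*.

The indicator of $\theta=k$ is a linear combination of terms $G(\gamma^{(0)})\prod_jF_j(z_j)$, where the $F_j$ are basis functions and $G$ is a monomial of degree $\nu=m_0$. At stage $s$, consider a term with $\deg G\le m_s$ and with $\nu'\ge1$ live factors. Apply Lemma 2 to the live blocks, with every $\chi_j=G$, with $g$ the majority vote, and with $t=\lceil\nu'/2\rceil$.

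Expand the remainder in the product basis. Its coefficients have degree at most $m_{s+1}$. Those of products with more than $\lfloor\nu'/2\rfloor$ live factors vanish on every possible $\gamma^{(s+1)}$, and we delete them. After $\sigma$ stages no live factor is left, so

$$\mathbf e_\theta(k)=a_k(\kappa_A)+\sum_l\mu_l(z)\,c_{k,l}(\kappa_B),$$

where $l$ takes at most $m_\sigma^\nu=O(1)$ values.

Regard each submodel $W_k$ as a vector over $\mathbb F$, padding it with $O(\log K)$ symbols. The first server returns $\sum_ka_k(\kappa_A)W_k$. The second returns $\sum_kc_{k,l}(\kappa_B)W_k$ for each $l$. The user knows $z$ and recovers $W_\theta$ from these $O(L+\log K)$ symbols. ∎

## VIII. Conclusion

For every fixed $T$, private reading needs only $T+1$ replicated servers to achieve quasi-polylogarithmic communication, and a point function can be shared among $2T+1$ servers at a similar cost. On secure coded storage with dropouts, this yields an exact boundary between quasi-polylogarithmic and linear communication. It also yields the optimal costs of linear schemes with short queries and fixed encoders and decoders.

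Two questions remain open. The first is whether the exponent of $\log\log K$ can be made independent of $T$. The second is the capacity for $L\ll K$ when the decoder may depend on the queries, which by Theorem 4 can be positive where fixed linear decoders fail altogether.
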